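\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Veff}{V_{\rm eff}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The $\beta$ ensembles at complex $\beta$]{Large $N$ Expansion and Fisher Zeros of the $\beta$ Ensembles at Complex $\beta$}
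\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the large $N$ expansion of the circular and Hermitian $\beta$ ensembles holds, to all orders, throughout the half-plane $\re\beta>0$. The potential is analytic and off-critical, and the support may have any number of components. For non-real $\beta$ the partition function is exponentially smaller than the integral of the modulus of its integrand, so concentration of measure is not available. We account for this cancellation by deforming contours in the Killip--Nenciu and Dumitriu--Edelman models. When the support is connected, the partition function has no zeros in a given compact subset of the half-plane once $N$ is large, and the connected resolvents have the expansion proposed by Witte and Forrester. When it is disconnected, the zeros in $\beta$ follow those of a theta function. For two components we locate them explicitly on a fan of rays. For real $\beta$ we deduce a local limit theorem for the energy.
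\end{abstract}

\subjclass[2020]{60B20, 15B52, 82B26, 41A60}
\maketitle

\section{Introduction}\label{Intro}

The global theory of the $\beta$ ensembles is built on the loop equations. These come from an integration by parts, so they hold for every complex $\beta=2\kappa$ in the half-plane $\Hp=\{\re\kappa>0\}$. Their formal solution is a series in $1/N$ with coefficients analytic in $\kappa$. It is a separate question whether this series describes the ensemble. For real $\beta$ it does, by theorems of Borot and Guionnet \cite{BG1,BG2}, whose proofs start from concentration of measure.

To fix notation, let $\T=\R/2\pi\Z$ and $G(x,y)=\log|e^{ix}-e^{iy}|$. The circular ensemble with potential $V$ and source $\varphi$ has energy and partition function
\begin{equation}\label{ZN}
H_N=-\sum_{i\ne j}G(x_i,x_j)+N\sum_{i=1}^NV(x_i),\qquad
Z_N(\kappa,\varphi)=\int_{\T^N}e^{-\kappa H_N+\sum_i\varphi(x_i)}\,dx .
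\end{equation}
Its connected resolvents are, for $|z_j|\neq1$,
\begin{equation}\label{Wl}
W_l(z_1,\ldots,z_l)=\partial_{t_1}\cdots\partial_{t_l}
\log Z_N\Big(\kappa,\varphi+\sum_jt_j\frac{e^{ix}+z_j}{e^{ix}-z_j}\Big)\Big|_{t=0}.
\end{equation}

The difficulty at complex $\kappa$ is already visible for the Dyson ensemble $V=\varphi=0$. Here (see e.g.\ \cite[Ch.~4]{For})
\begin{equation}\label{ZC}
Z^C_N(\kappa)=(2\pi)^N\frac{\Gamma(1+\kappa N)}{\Gamma(1+\kappa)^N}
\sim(2\pi)^N\sqrt{2\pi\kappa N}\,N^{\kappa N}e^{Np(\kappa)},
\end{equation}
where $p(\kappa)=\kappa\log\kappa-\kappa-\log\Gamma(1+\kappa)$. Off the real axis $\re p(\kappa)<p(\re\kappa)$, by \eqref{Levy} below. The integral is therefore exponentially smaller than the integral of the modulus, and even an event of exponentially small probability cannot simply be discarded. For general $V$ it is not clear that $Z_N\ne0$, and hence that \eqref{Wl} is defined.

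Our starting point is the work of Witte and Forrester \cite{WF}. They derived the circular loop equations for general potentials and all $\kappa\in\Hp$, and solved them on the basis of an expansion $W_l\sim\sum_{k\ge l-2}N^{-k}W_l^{(-k)}$. They arrived at this form by balancing powers of $N$ \cite[Prop.~4.1]{WF}. We will prove it in the whole half-plane, and determine what replaces it when the support splits. The $N$-independent potentials of \cite{WF} correspond to $V=0$ with general $\varphi$.

We write $\mu(f)=\int f\,d\mu$. Call a lower semicontinuous $V:\T\to\R\cup\{+\infty\}$ \emph{regular} if there are a constant $c_V$ and a probability measure $\mu=\rho\,dx$, with support $S$ and potential $U(x)=\mu(G(x,\cdot))$, such that the following hold.
\begin{enumerate}
\item[(i)] $V$ is real analytic near $S$, and $\Veff:=V-2U-c_V$ is zero on $S$ and positive off $S$.
\item[(ii)] Either $S=\T$ and $\rho$ is analytic and positive, in which case we put $r=0$; or $S$ consists of $r\ge1$ disjoint arcs $S_h=[x_h^-,x_h^+]$, on each of which $\rho(x)/\sqrt{(x-x_h^-)(x_h^+-x)}$ is analytic and positive, endpoints included.
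\end{enumerate}
These are the usual off-criticality conditions, and $\mu$ is the equilibrium measure. Fix $B>0$ and a complex neighbourhood of $S$. Let $\cB$ be the set of measurable complex functions $\varphi$ on $\T$ which satisfy $|\varphi|\le B(1+|V|)$, and which are holomorphic and bounded by $B$ in that neighbourhood. Put
\begin{gather}
I=\mu(V)-\mu(U),\qquad \cS=\mu\big(\log(2\pi\rho)\big),\qquad \varkappa=\tfrac1{12}(\kappa+\kappa^{-1}-3),\notag\\
\cZ_N(\kappa,\varphi)=Z_N^C(\kappa)\,N^{r\varkappa}\exp\big(-\kappa N^2I+(\kappa-1)N\cS+N\mu(\varphi)\big).\label{calZ}
\end{gather}
Let $\eps_h=\mu(S_h)$. For $n\in\R^r$ let $\omega_n$ be the signed measure on $S$, with mass $n_h$ on $S_h$, that minimises $-\iint G\,d\omega\,d\omega$. The minimum $T(n)$ is a positive definite quadratic form. Finally let
\[
\mathcal L_N=\Big\{n\in\R^r:\ n_h+N\eps_h\in\Z,\ \sum_hn_h=0\Big\}.
\]
For $r\le1$ this set is the single point $n=0$, with $\omega_0=0$.

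\begin{theorem}\label{main}
Let $V$ be regular. There are a function $F(\kappa,\varphi)$ and polynomials $P_k(n;\kappa,\varphi)$ in $n$, all holomorphic in $\kappa\in\Hp$ and polynomial in $\varphi$, such that for every $K\ge0$
\begin{multline}\label{expansion}
\frac{Z_N(\kappa,\varphi)}{\cZ_N(\kappa,\varphi)}
=e^{F(\kappa,\varphi)}\sum_{n\in\mathcal L_N}e^{-\kappa T(n)+\omega_n((\kappa-1)\log\rho+\varphi)}
\Big(1+\sum_{k=1}^K\frac{P_k(n;\kappa,\varphi)}{N^k}\Big)\\+O(N^{-K-1}).
\end{multline}
The error is uniform for $\varphi\in\cB$ and for $\kappa$ in compact subsets of $\Hp$.
\end{theorem}

No larger open set of $\kappa$ is possible, since for $\re\kappa<0$ the integral \eqref{ZN} diverges when $N$ is large. The Hermitian ensembles are a special case (Remark \ref{line}). We draw three consequences.
\begin{itemize}
\item If $S$ is connected, the zeros of $Z_N$ in $\kappa$, known as Fisher zeros, leave every compact subset of $\Hp$, and the $W_l$ have the expansion of \cite{WF} (Corollary \ref{onecut}).
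\item If $S$ has two components, Fisher zeros do in general remain. There is an explicit real number $v$ such that they lie asymptotically on the rays through the points $|v|+(2l+1)\pi i$, $l\in\Z$ (Proposition \ref{twocut}).
\item For real $\kappa$ the energy obeys a local limit theorem on intervals of bounded length (Corollary \ref{LLT}).
\end{itemize}

The main step is the bound $|Z_N|\le N^C|\cZ_N|$, which captures the cancellation up to a power of $N$. Once this is known, an expansion to all orders on the real axis extends to $\Hp$ by the two-constants theorem.

In \S\ref{Defs} we introduce two reference ensembles and prove two preliminary lemmas. In \S\ref{Linear} we bound their Laplace transforms at complex $\kappa$, with the sharp Gaussian constant. The polynomial bound for general $V$ is deduced in \S\ref{Poly}. In \S\ref{Loop} we solve the loop equations and complete the proof of Theorem \ref{main}. The consequences are worked out in \S\ref{Special}, and \S\ref{Survey} relates the results and methods to earlier work.

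\section{Definitions and Preliminary Estimates for General $N$, $\beta$}\label{Defs}

Throughout, $\kappa$ ranges over a compact set $\cK\subset\Hp$ and $s=\re\kappa$. Positive constants $C,c$ may depend on $\cK$ and on the other fixed data, and may change from line to line. We use two reference ensembles, each with a base set $A$, a limiting measure $\sigma$, a cutoff $\chi$ and basis functions $e_j$.

\emph{The circular ensemble} has complex density $\prod_{i<j}|e^{iy_i}-e^{iy_j}|^{2\kappa}/Z_N^C$. Here $A=\T$, $\sigma$ is uniform, $\chi=1$, and the $e_j$ are the functions $m^{-1/2}\cos my$ and $m^{-1/2}\sin my$, $m\ge1$.

\emph{The Gaussian ensemble} has complex density $\prod_{i<j}|y_i-y_j|^{2\kappa}e^{-\kappa N\sum y_i^2/2}/Z^G_N$ on $\R^N$. Here $A=[-a,a]$ with $a>2$, and $\sigma$ is the semicircle law on $[-2,2]$. The $e_j$ are the Chebyshev polynomials $\sqrt{2/m}\,T_m(y/a)$, $m\ge1$. The cutoff $\chi$ takes values in $[0,1]$, equals $1$ near $[-2,2]$, is supported in $(-a,a)$, and obeys the Gevrey bounds
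\begin{equation}\label{Gevrey}
|\chi^{(j)}|\le C^{j+1}j!^{21/20},\qquad j\ge0 .
\end{equation}
Such cutoffs exist, equal to $1$ on any given compact subset of $(-a,a)$ \cite[\S\S1.3, 1.4]{Hor}. Mehta's integral \cite[Ch.~4]{For} reads
\[
Z^G_N=(2\pi)^{N/2}(\kappa N)^{-N/2-\kappa N(N-1)/2}\prod_{j=1}^N\frac{\Gamma(1+j\kappa)}{\Gamma(1+\kappa)}.
\]
Stirling's formula and Euler--Maclaurin summation then give
\begin{equation}\label{Mehta}
z(N):=\frac{Z^G_Ne^{3\kappa N^2/4}}{N!}
=\frac{Z_N^C}{N!}\,e^{(\kappa-1)N/2}N^{\varkappa}\exp\Big(\sum_{k=0}^Kc_k(\kappa)N^{-k}+O(N^{-K-1})\Big),
\end{equation}
with $c_k$ holomorphic in $\Hp$. We set $z(0)=1$.

In both cases $\langle\cdot\rangle$ denotes integration against the complex density times $\prod_i\chi(y_i)$. We put
\[
L=\sum_i\delta_{y_i}-N\sigma,\qquad X_j=L(e_j),\qquad \Phi_N(f)=\langle e^{L(f)}\rangle .
\]
Let $m_j$ be the degree of $e_j$, and fix $\delta>0$. For complex $f={\rm const}+\sum f_je_j$ set
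\[
|f|^2=\sum_j|f_j|^2,\qquad \|f\|^2=\sum_je^{2\delta m_j}|f_j|^2 .
\]
The constant does not affect $L(f)$ and is taken to be zero. The \emph{neighbourhood of width} $\delta$ of $A$ is $\{|\im y|<\delta\}$ in the circular case and $\{a\cos x:|\im x|<\delta\}$ in the Gaussian case. If $\|f\|<\infty$ then $f$ is holomorphic there, and is $O(\|f\|)$ in any smaller width.

Up to an additive constant, the logarithmic kernel on $A$ is $-\sum_je_j(y)e_j(y')$. Thus $|X|^2=\sum X_j^2$ is the logarithmic energy of a signed measure on $A$ with mass zero and coordinates $X_j$. The first lemma records what absolute values can give.

\begin{lemma}\label{crude}
For regular $V$ and $N\ge2$,
\begin{equation}\label{Onsager}
H_N\ge N^2I-N\log N-CN+N\sum_i\Veff(x_i).
\end{equation}
For both reference ensembles and $N\ge\max(2,2/\delta)$,
\begin{equation}\label{crudePhi}
|\Phi_N(f)|\le\exp\Big(\frac{|\re f|^2}{4s}+\frac CN\|f\|^2+CN\log N\Big).
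\end{equation}
\end{lemma}

\begin{proof}
Let $q=1-1/N$ and $G_q(x,y)=\log|1-qe^{i(x-y)}|=-\sum_jq^{m_j}e_j(x)e_j(y)$. The function $G_q-G-\frac12\log q$ is non-negative and has mean $O(1/N)$. Hence replacing $G$ by $G_q$ changes the potential of a bounded density by $O(1/N)$, uniformly. Also $G_q(x,x)=-\log N$. Expanding the empirical measure about $N\mu$ gives
\begin{multline*}
\sum_{i\ne j}G(x_i,x_j)\le-\sum_jq^{m_j}\Big(\sum_ie_j(x_i)-N\mu(e_j)\Big)^2\\
+2N\sum_iU(x_i)-N^2\mu(U)+N\log N+CN .
\end{multline*}
Since $I=\mu(U)+c_V$, this proves \eqref{Onsager}.

Taking $\mu=\sigma$ and using \eqref{ZC}, we see that the circular density has modulus at most $N^{CN}\exp(-s\sum q^{m_j}X_j^2)$. The same bound holds on $A^N$ for the Gaussian density. To see this, put $y=a\cos x$, so that $\log|y-y'|=G(x,x')+G(x,-x')+\log(a/2)$. Then repeat the computation, using \eqref{Mehta} and the standard facts
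\begin{equation}\label{VG}
V^G(y):=\tfrac12y^2-1-2\int\log|y-y'|\,d\sigma(y')\ge0,\qquad \iint\log|y-y'|\,d\sigma\,d\sigma=-\tfrac14 .
\end{equation}
(The function $V^G$ vanishes on $[-2,2]$, and outside it has slope $\pm\sqrt{y^2-4}$.) Finally $X_j\re f_j-sq^{m_j}X_j^2\le q^{-m_j}(\re f_j)^2/4s$ and $q^{-m}-1\le Ce^{2\delta m}/N$, which gives \eqref{crudePhi}.
\end{proof}

The second lemma is a Hubbard--Stratonovich formula for complex quadratic forms, arranged so that it converges absolutely. It applies to any index set with a bounded number of indices of each degree $m_j\ge0$.

\begin{lemma}\label{HS}
Let $P$ be a complex symmetric matrix with $|P_{ij}|\le Ce^{-4\delta(m_i+m_j)}$ and $\re P\le(1-\theta)s$, where $0<\theta<1$. For every truncation of $P$ to finitely many indices there is a complex measure $\varpi$ on complex vectors $\xi$ such that, for real $X$,
\begin{equation}\label{HSeq}
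e^{X\cdot PX}=\int e^{\xi\cdot X}d\varpi(\xi),\qquad
\int\exp\Big(\frac{|\re\xi|^2}{4s}+\eta_0\|\xi\|^2\Big)d|\varpi|(\xi)\le C .
\end{equation}
Here $\eta_0>0$ and $C$ do not depend on the truncation. If $P$ is real, then $\varpi$ is a Gaussian probability measure and no truncation is needed.
\end{lemma}

\begin{proof}
Let $E={\rm diag}(e^{-2\delta m_j})$, so that $E^{-1}PE^{-1}$ has bounded Hilbert--Schmidt norm. Split $X=X'+X''$ into the parts of degree at most $m_*$ and greater than $m_*$. Then
\[
X\cdot(\re P)X\le(1-\theta)s|X'|^2+o(1)\big(|X'|^2+|EX''|^2\big),\qquad m_*\to\infty .
\]
Let $D$ be diagonal, equal to $(1-\theta/2)s$ in degrees up to $m_*$ and to $E^2$ in higher degrees. For a large fixed $m_*$ we have $D\le(1-\theta/2)s$ and $D\le CE^2$. Moreover $M=E^{-1}(D-P)E^{-1}$ is bounded, $\re M\ge c$, and $\im M$ has bounded Hilbert--Schmidt norm.

Now $e^{X\cdot DX}=\E e^{g\cdot X}$ for a centred real Gaussian vector $g$ of covariance $2D$. Also
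\[
e^{-EX\cdot MEX}=\det(4\pi M)^{-1/2}\int e^{iEt\cdot X}e^{-t\cdot M^{-1}t/4}\,dt .
\]
Since $\re M^{-1}=M^{-1}(\re M)\bar M^{-1}\ge c$, the modulus of this measure in $t$ is a multiple of a Gaussian law with bounded covariance. The multiple is
\[
\big(|\det M|/\det\re M\big)^{1/2}\le\exp\big(C\|\im M\|_{\rm HS}^2\big).
\]
Take $\xi=g+iEt$. For small $\eta_0$ the $g$ integral in \eqref{HSeq} is $\prod_j(1-D_j/s-4\eta_0e^{2\delta m_j}D_j)^{-1/2}\le C$. The $t$ integral is bounded as well, because $\|Et\|^2=\sum e^{-2\delta m_j}t_j^2$. If $P$ is real then $M$ is real, and the construction works in infinite dimensions.
\end{proof}

\section{Linear Statistics of the Dyson Circular and Gaussian Ensembles at Complex $\beta$}\label{Linear}

We now replace the factor $N^{CN}$ in \eqref{crudePhi} by a power of $N$, while keeping the constant $1/4s$.

\begin{proposition}\label{key}
For both reference ensembles there is $C_0=C_0(\cK)$ with the following property. For all $\delta,\eta>0$ there is $C$ such that, for all $N\ge1$, $\kappa\in\cK$ and complex $f$,
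\begin{equation}\label{keyeq}
|\Phi_N(f)|\le CN^{C_0}\exp\Big(\frac{|\re f|^2}{4s}+\eta\|f\|^2\Big).
\end{equation}
\end{proposition}

For bounded $N$ this is clear from $|L(f)|\le CN\|f\|$. In both proofs we therefore take $N$ as large as we please.

\subsection{The Dyson circular ensemble}
We recall the model of Killip and Nenciu, with the coefficients in reversed order (\cite[Thm.~1.2, Prop.~B.2]{KN}; see also \cite[\S2]{KS}). Take independent uniform angles $\theta_0,\ldots,\theta_{N-1}$ and independent radii $t_0,\ldots,t_{N-2}\in(0,1)$, where $u_j=-\log(1-t_j^2)$ has density
\begin{equation}\label{expdens}
\kappa(j+1)e^{-\kappa(j+1)u},\qquad u>0 .
\end{equation}
Put $t_{N-1}=1$ and $\alpha_j^\pm=t_je^{\pm i\theta_j}$, and define
\[
B_0^\pm(z)=z,\qquad B^\pm_{j+1}(z)=z\,\frac{B_j^\pm(z)-\alpha_j^\mp}{1-\alpha_j^\pm B_j^\pm(z)}.
\]
For $\kappa>0$, the points defined by $\prod_i(1-ze^{\mp iy_i})=\prod_{j=0}^{N-1}(1-\alpha_j^\pm B_j^\pm(z))$ form the circular ensemble. By analytic continuation, the resulting formula for averages of bounded functions holds for all $\kappa\in\Hp$.

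\begin{proof}[Proof of Proposition \ref{key} in the circular case]
Let $R=e^{-\delta/2}$. Taking Taylor coefficients of the logarithm of the product gives
\begin{equation}\label{Lsum}
L(f)=\sum_{j=0}^{N-1}Y_j,\qquad Y_j=\sum_\pm\oint_{|z|=R}h^\pm(z)\log\big(1-\alpha_j^\pm B_j^\pm(z)\big)\,dz,
\end{equation}
where $h^\pm$ depend only on $f$ and $|h^\pm|\le C\|f\|$.

Choose $t_*>0$ with $R+t_*\le1-t_*R$ and $R':=R/(1-t_*)<1$. We allow each $t_j$ to lie either in $(0,1]$ or in the complex disc $|t_j|\le t_*$. By induction $|B_j^\pm|\le R$ on $|z|=R$. Indeed, for real $t_j$ the M\"obius map preserves the unit disc, and for complex $t_j$ the choice of $t_*$ applies. Thus \eqref{Lsum} is holomorphic in each $t_j$ in the disc, and
\begin{equation}\label{Ybound}
|Y_j|\le C\|f\|\,|t_j|\max_{\pm,\,|z|=R}|B_j^\pm|,\qquad |B^\pm_{j+1}|\le R'|B_j^\pm|+C|t_j| .
\end{equation}

Let $j_0=\lceil C_*(1+\|f\|^{3/2})\rceil$, with $C_*$ a large constant. If $j_0\ge N-1$ then $N\log N\le C(1+\|f\|)^{7/4}$, and \eqref{crudePhi} already gives the claim. Suppose $j_0<N-1$. For $j_0\le j\le N-2$ we move the contour of $u_j$ as follows. It leaves $0$ along the ray on which $\kappa u>0$, until $|u|=t_*^2$. It then returns to the real axis along a circular arc, and continues to $+\infty$. This is legitimate because $|t_j|^2=|1-e^{-u_j}|\le|u_j|$ for $\re u_j\ge0$.

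Now take absolute values, fix the radii, and integrate over $\theta_{N-1},\ldots,\theta_{j_0}$ in that order. The function $B_j^\pm$ depends only on coefficients of index less than $j$, so $Y_j$ has mean zero in $\theta_j$. By \eqref{Ybound},
\[
|Y_j|\le C\|f\|\,|t_j|\,d_j,\qquad d_j=R'^{\,j-j_0}+\sum_{j_0\le i<j}R'^{\,j-1-i}|t_i| .
\]
A real centred variable bounded by $x$ has exponential moment at most $\cosh x\le\exp(x^{3/2})$. By Young's convolution inequality, with sums over $j_0\le j\le N-2$,
\[
\sum(|t_j|d_j)^{3/2}\le\sum(|t_j|^3+d_j^3)\le C\Big(1+\sum|t_j|^3\Big).
\]
The angular average of $\exp\sum_{j\ge j_0}\re Y_j$ is therefore at most
\[
e^{C\|f\|+\gamma}\prod_{j=j_0}^{N-2}e^{\gamma|t_j|^3},\qquad \gamma=C\|f\|^{3/2},
\]
with $C$ independent of $C_*$.

Next integrate $e^{\gamma|t_j|^3}$ against the modulus of \eqref{expdens}. On the initial ray that modulus is $|\kappa|(j+1)e^{-|\kappa|(j+1)|u|}$, which has mass at most $1$. The rest of the contour has mass $O(e^{-cj})$. Since $\gamma\le Cj/C_*$, the integral is at most $1+C\gamma j^{-3/2}+Ce^{-cj/2}$ when $C_*$ is large. The product over $j$ is at most $Ce^{C\gamma}$.

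For the first $j_0$ coefficients, the modulus of the measure is $(|\kappa|/s)^{j_0}$ times their law at the real parameter $s$. By \eqref{Ybound}, $\sum_{j<j_0}\re Y_j$ differs by $O(\|f\|)$ from the statistic $L(\re f)$ of the ensemble with $j_0+1$ points. Applying \eqref{crudePhi} to that ensemble gives
\[
|\Phi_N(f)|\le C\exp\Big(\frac{|\re f|^2}{4s}+\frac{C\|f\|^2}{j_0}+Cj_0\log j_0\Big).
\]
The last two terms are $O((1+\|f\|)^{7/4})$. This proves \eqref{keyeq}, with $C_0=0$.
\end{proof}

\subsection{The Gaussian ensemble}
By the theorem of Dumitriu and Edelman \cite{DE}, continued analytically in $\kappa$, the $y_i$ are the eigenvalues of a symmetric tridiagonal matrix $J$ with independent entries. Each diagonal entry is $2x/\sqrt N$, where $x$ has density $\sqrt{2\kappa/\pi}\,e^{-2\kappa x^2}$. The entry $(k,k+1)$ is $(\sqrt k+x)/\sqrt N$, where $x>-\sqrt k$ has density
\begin{equation}\label{nuk}
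\nu_k(x)=\sqrt{2\kappa/\pi}\,\big(1+O(1/k)\big)\,(1+x/\sqrt k)^{2\kappa k-1}e^{-\kappa x^2-2\kappa\sqrt k\,x}.
\end{equation}
The factor $1+O(1/k)$ is a constant, estimated by Stirling's formula. Let $J^*$ be the matrix obtained by setting every $x=0$. Its spectrum lies in $[-2,2]$.

For $0<R\le a$ let $u_l(R)=\frac1{2\pi}\int_0^{2\pi}u(R\cos\theta)\cos l\theta\,d\theta$, and put $(u,u)_R=2\sum_{l\ge1}l\,u_l(R)^2$. For real $u$ we have $(u,u)_a=|u|^2$.

\begin{lemma}\label{Jstar}
We have $\Tr f(J^*)=N\sigma(f)+O(\|f\|)$. For real $g$,
\[
\frac1N\Big(\sum_{k=1}^Ng'(J^*)_{kk}^2+\sum_{k=1}^{N-1}g'(J^*)_{k,k+1}^2\Big)\le\frac12|g|^2+\frac CN\|g\|^2 .
\]
\end{lemma}

\begin{proof}
Let $u=T_m(\cdot/2)$ and $l\in\{0,1\}$. The entry $u(J^*)_{k,k+l}$ involves only rows within distance $m+1$ of $k$. Suppose $m+1<k<N-m-1$. In those rows the off-diagonal entries differ from $\sqrt{k/N}$ by at most $(m+1)/\sqrt{kN}$, and if they were all equal to $\sqrt{k/N}$ the entry would be $u_l(2\sqrt{k/N})$. By the three-term recurrence, $u$ is Lipschitz with constant $Cm^2$ on symmetric matrices of norm at most $2$. Each remaining $k$ contributes $O(1)$, so
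\[
\sum_k\big|u(J^*)_{k,k+l}-u_l(2\sqrt{k/N})\big|\le C(m+1)^3 .
\]
Summing Chebyshev series, the left side is $O(\|f\|)$ for $u=f$ and $O(\|g\|)$ for $u=g'$. We are left with Riemann sums of functions of bounded variation. The first claim follows from $\int_0^1f_0(2\sqrt t)\,dt=\sigma(f)$.

For the second, write $\gamma_l=(g')_l$. Differentiating $g(R\cos\theta)$ in $R$ and in $\theta$ gives $\partial_Rg_l=\frac12(\gamma_{l-1}+\gamma_{l+1})$ and $lg_l=\frac R2(\gamma_{l-1}-\gamma_{l+1})$. The sum for $\partial_R(g,g)_R$ therefore telescopes to $R(\gamma_0^2+\gamma_1^2)\ge0$. Hence
\[
\int_0^1(\gamma_0^2+\gamma_1^2)(2\sqrt t)\,dt=\tfrac12(g,g)_2\le\tfrac12(g,g)_a . \qedhere
\]
\end{proof}

The next lemma treats a single entry. The loss for $\Lambda=\tau=0$ is of order $1/k$, and this is what produces a power of $N$.

\begin{lemma}\label{site}
There are constants $M,C$, depending only on $\cK$, such that the following holds for large $N$. Let $|\lambda|\le\Lambda\le N^{1/8}$, $0\le\tau\le N^{-1/3}$ and $M(1+\Lambda^2)\le k\le N$. Then the half-line $x>-\sqrt k$ can be deformed, inside the disc $|x|\le\min(\sqrt k/2,2N^{1/5})$, to a contour on which
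\begin{equation}\label{siteeq}
\log\int|e^{\lambda x}\nu_k(x)|e^{\tau|x|^2}|dx|\le\re\frac{\lambda^2}{8\kappa}
+C\Big(\frac1k+\frac{\Lambda+\Lambda^3}{\sqrt k}+\tau(1+\Lambda^2)\Big).
\end{equation}
The same holds, with $k=N$, for the density of a diagonal entry. For every $k\ge1$, the left side taken over the undeformed half-line is at most $C(1+\Lambda^2)$.
\end{lemma}

\begin{proof}
For real $x$ and $2sk\ge1$, the inequality $(1+y)e^{-y}\le1$ gives $|\nu_k(x)|\le Ce^{-sx^2+|x|}$. For the finitely many smaller $k$ there is also an integrable singularity at $-\sqrt k$. This proves the last assertion.

For $|x|\le\sqrt k/2$, \eqref{nuk} becomes
\[
\nu_k(x)=\sqrt{2\kappa/\pi}\exp\Big(-2\kappa x^2+\frac{h(x)}{\sqrt k}+O\Big(\frac{1+|x|^4}k\Big)\Big),\qquad h(x)=\tfrac23\kappa x^3-x .
\]
Put $x_0=\lambda/4\kappa$, $w=e^{-i(\arg\kappa)/2}$ and $\varrho=\min(\epsilon\sqrt k,N^{1/5})$. We take $\epsilon$ small and then $M$ large, so that $(1+\Lambda)/\varrho$ is small. The contour consists of the segment $x=x_0+wu$, $-\varrho\le u\le\varrho$, the chords joining its ends $x_0\pm w\varrho$ to $\pm\varrho$, and the real points with $|x|\ge\varrho$.

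On the chords $\re(\kappa x^2)\ge c\varrho^2$, and all the other terms in the exponent are small multiples of $\varrho^2$. The chords and the real part thus contribute $O(e^{-c\varrho^2})$. This is $O(k^{-1})$ times $|e^{\lambda^2/8\kappa}|$.

On the segment, $\lambda x-2\kappa x^2=\lambda^2/8\kappa-2|\kappa|u^2$ and $h(x)=h(wu)+O(\Lambda+\Lambda^3+\Lambda u^2)$. The terms of the exponent that do not depend on $u$ are bounded by the right side of \eqref{siteeq}. What remains is at most
\[
\sqrt{2|\kappa|/\pi}\int_{-\varrho}^{\varrho}e^{-2|\kappa|u^2+b(u)}du,\qquad
b(u)=\frac{\re h(wu)}{\sqrt k}+C\Big(\frac\Lambda{\sqrt k}+\tau\Big)u^2+\frac{Cu^4}k .
\]
Here $|b(u)|\le|\kappa|u^2+1$. Use $e^b\le1+b+b^2e^{|b|}$. The first term of $b$ is odd and integrates to zero, so the integral is at most $1+C(1/k+\Lambda/\sqrt k+\tau)$. For a diagonal entry the same argument applies with $h=0$.
\end{proof}

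\begin{proof}[Proof of Proposition \ref{key} in the Gaussian case]
If $\|f\|>N^{3/5}$ the claim follows from \eqref{crudePhi}. Suppose then that $\|f\|\le N^{3/5}$.

\emph{Making the integrand entire.} Take a second cutoff $\chi_1$ as in \eqref{Gevrey}, equal to $1$ on the support of $\chi$. We may replace $f$ by $\chi_1f$. By \eqref{Gevrey} and Cauchy's estimates, the Fourier transforms of $\chi$ and of $\chi_1f/\|f\|$ are $O(e^{-c|\xi|^{20/21}})$. Let $\tilde\chi$ and $\tilde f$ be the entire functions obtained from $\chi$ and $\chi_1f$ by deleting the frequencies $|\xi|>N^2$. On $\R$ this changes the functions and their first derivatives by $O(e^{-N^{9/5}})$. The complex density has total variation at most $N^{CN}$, and $N\|f\|\le N^{8/5}$. Hence $\Phi_N(f)$ differs by $o(1)$ from the integral, over the entries of $J$, of the entire function
\[
\Psi(J)=\det\tilde\chi(J)\,\exp\big(\Tr\tilde f(J)-N\sigma(f)\big).
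\]

\emph{Bounding it at complex entries.} Suppose that $|\im x|\le2N^{1/5}$ for every entry. Then $\|\im J\|_{\rm op}\le N^{-1/4}$, so for $|\xi|\le N^2$
\[
\|e^{i\xi J}\|_{\rm op}\le e^{|\xi|N^{-1/4}}\le e^{|\xi|^{7/8}} .
\]
This growth is dominated by the decay of the Fourier transforms. By Duhamel's formula, the second derivative of $\Tr e^{i\xi J}$ along the segment from $J^*$ to $J$ is at most $\xi^2e^{|\xi|^{7/8}}\|J-J^*\|^2_{\rm HS}$ in modulus. Therefore
\[
\Tr\tilde f(J)=\Tr\tilde f(J^*)+\Tr\big(\tilde f'(J^*)(J-J^*)\big)+O\big(\|f\|\,\|J-J^*\|_{\rm HS}^2\big).
\]
For the same reason $\tilde\chi''$ is bounded in the strip $|\im y|\le N^{-1/4}$, which contains the eigenvalues $y_i$ of $J$. Since $\tilde\chi$ is real on $\R$, it follows that $|\tilde\chi(y)|\le1+Ce^{-N^{9/5}}+C(\im y)^2$ in the strip. Schur's inequality $\sum(\im y_i)^2\le\|\im J\|_{\rm HS}^2$ now gives $|\det\tilde\chi(J)|\le C\exp(C\|J-J^*\|_{\rm HS}^2)$. Together with Lemma \ref{Jstar}, these bounds yield
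\[
|\Psi(J)|\le Ce^{C\|f\|}\prod_{\rm entries}|e^{\lambda x}|e^{\tau|x|^2},\qquad \tau=\frac{C(1+\|f\|)}N .
\]
Here $\lambda=2N^{-1/2}f'(J^*)_{k,k+l}$ for the entry $(k,k+l)$, $l=0,1$. In particular $|\lambda|\le\Lambda:=C\|f\|N^{-1/2}$.

\emph{Deforming the contours.} Use the contour of Lemma \ref{site} for every entry, except for the off-diagonal entries with $k<M(1+\Lambda^2)$, which stay real. The integral of the last bound factorises, and its logarithm is at most
\[
\sum_{\rm entries}\re\frac{\lambda^2}{8\kappa}+C_0\log N
+C\Big(\|f\|+\sqrt N(\Lambda+\Lambda^3)+N\tau(1+\Lambda^2)+(1+\Lambda^2)^2\Big).
\]
The last bracket is $O(1+\|f\|+N^{-2/5}\|f\|^2)$. Maximising over $\im\lambda$ shows that $\re(\lambda^2/\kappa)\le(\re\lambda)^2/s$. By Lemma \ref{Jstar} with $g=\re f$, the first sum is then at most $|\re f|^2/4s+C\|f\|^2/N$. This proves \eqref{keyeq}.
\end{proof}

\section{A Polynomial Bound for General $N$, $\beta$ Circular Ensembles with Potential}\label{Poly}

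We pass to a general potential by the change of variables of Shcherbina \cite{Sh2}. Suppose first that $r\ge1$. Let $\zeta_h:[-2,2]\to S_h$ be the increasing map that carries $\eps_h\sigma$ to $\mu|_{S_h}$. At an endpoint, both distribution functions are the $3/2$ power of an analytic function with a simple zero. Hence $\zeta_h$ is analytic, with $\zeta_h'>0$, near some $[-a_0,a_0]$, $a_0>2$. We take $a_0$ so close to $2$ that the images of this interval are disjoint proper arcs on which $V$ and $\varphi$ are analytic. For $2<a\le a_0$ the functions
\begin{gather*}
K_{hh'}(y,y')=G(\zeta_h(y),\zeta_{h'}(y'))-\delta_{hh'}\log|y-y'|,\qquad
w_h=(1-\kappa)\log\zeta_h'+\varphi\circ\zeta_h
\end{gather*}
are analytic on $A^2$ and on $A$ respectively, and $K_{hh}(y,y)=\log\zeta'_h(y)$.

Given $n\in\R^r$ and measures $L_h$ on $A$ of mass zero, put $\nu_h=L_h+n_h\sigma$ and
\begin{equation}\label{Qdef}
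Q(n,L)=\sum_{h,h'}\iint K_{hh'}\,d\nu_h\,d\nu_{h'}+\sum_h\Big(n_hL_h(y^2/2)-\frac{n_h^2}4\Big).
\end{equation}
We regard $Q$ as a real quadratic form in $n$ and the coordinates $X=(L_h(e_j))_{h,j}$, and we give the $n_h$ degree zero. For small $\delta$ its coefficients decay as required in Lemma \ref{HS}, and the norms $\|w_h\|$ are bounded.

When $r=0$, let $\zeta$ be an analytic diffeomorphism of $\T$ that carries $\sigma$ to $\mu$. Put $K(y,y')=G(\zeta(y),\zeta(y'))-G(y,y')$ and $Q=\iint K\,dL\,dL$, and define $w$ as above. In this case there is no $n$.

\begin{lemma}\label{coercive}
If $a_0$ is close enough to $2$, there is $\theta>0$ such that $Q\le(1-\theta)|X|^2-\theta|n|^2$.
\end{lemma}

\begin{proof}
Every finite sequence $X$ comes from measures $L_h$ of finite energy. Let $\pi=\sum_h\zeta_{h*}\nu_h$. By \eqref{VG},
\begin{equation}\label{Qenergy}
Q-|X|^2=\iint G\,d\pi\,d\pi+\sum_hn_hL_h(V^G).
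\end{equation}
Now $-\iint G\,d\pi\,d\pi=\sum_{m\ge1}|\pi(e^{imx})|^2/m$. This also controls the mass of $\pi$, because $\pi$ vanishes on a fixed open set (or has mass zero, if $r=0$). It is thus comparable to $\|\pi\|^2_{H^{-1/2}}$. Smooth cutoffs and diffeomorphisms act boundedly on $H^{-1/2}$, so it is at least $c(|X|^2+|n|^2)$, and $c$ does not decrease when $a$ is lowered. The Lipschitz constant of $V^G$ on $A$ is $O(\sqrt{a-2})$. Hence the last sum in \eqref{Qenergy} is $O(\sqrt{a-2}\,|n||X|)$, and the lemma follows.
\end{proof}

For $r\ge1$ we carry the cutoff to $\T$, as the function $\hat\chi$ which equals $\chi\circ\zeta_h^{-1}$ on $\zeta_h(A)$ and is zero elsewhere. For fixed $m\ge0$ define
\[
Z_{N,m}^\chi(\varphi)=\int_{\T^{N-m}}e^{\kappa\sum_{i\ne j}G(x_i,x_j)}\prod_i\hat\chi(x_i)e^{-\kappa NV(x_i)+\varphi(x_i)}\,dx .
\]

\begin{proposition}\label{inner}
For $r\ge1$,
\begin{equation}\label{reduction}
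Z^\chi_{N,m}(\varphi)=(N-m)!\,e^{-\kappa N^2I+\kappa c_VNm}\sum_{(N_h)}\prod_hz(N_h)e^{N_h\sigma(w_h)}
\Big\langle e^{\kappa Q(n,L)+\sum_hL_h(w_h)}\Big\rangle .
\end{equation}
The sum is over $N_h\ge0$ with $\sum N_h=N-m$, we have put $n_h=N_h-N\eps_h$, and the average is over the product of Gaussian ensembles of sizes $N_h$. Moreover
\begin{equation}\label{innerbound}
|Z^\chi_{N,m}(\varphi)|\le CN^C\,|e^{\kappa c_VNm}\cZ_N(\kappa,\varphi)|,
\end{equation}
uniformly for $\varphi$ holomorphic and uniformly bounded in a fixed neighbourhood of $\bigcup_h\zeta_h(A)$. For $r=0$ we have $Z_N=\cZ_N\langle e^{\kappa Q+L(w)}\rangle$, with the average over the circular ensemble, and this average is bounded.
\end{proposition}

\begin{proof}
The equation $\Veff=0$ on $S_h$ says that
\[
V(\zeta_h(y))=c_V+\eps_h(\tfrac12y^2-1)+2\sum_{h'}\eps_{h'}\int K_{hh'}(y,y')\,d\sigma(y')
\]
on $[-2,2]$. By analyticity this holds on $A$. Assign $N_h$ points to the $h$th arc, and substitute $x=\zeta_h(y)$. The empirical measure of these points is $N\eps_h\sigma+\nu_h$. When the $K$ terms are expanded, the part linear in $\nu$ cancels against $V$. Using $\sum\eps_h\eps_{h'}\iint K_{hh'}d\sigma d\sigma=\mu(U)+\frac14\sum\eps_h^2$, we find that $\sum_{i\ne j}G(x_i,x_j)-N\sum V(x_i)$ equals
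\begin{multline*}
\sum_h\Big(\sum_{i\ne j}\log|y_{h,i}-y_{h,j}|-N\eps_h\sum_i(\tfrac12y_{h,i}^2-1)-\sum_i\log\zeta_h'(y_{h,i})-\frac{N^2\eps_h^2}4\Big)\\
+\sum_{h,h'}\iint K_{hh'}\,d\nu_h\,d\nu_{h'}-N^2I+c_VNm .
\end{multline*}
Since $N\eps_h=N_h-n_h$ and $\sigma(y^2)=1$,
\[
-N\eps_h\sum_i(\tfrac12y_{h,i}^2-1)-\frac{N^2\eps_h^2}4
=-\frac{N_h}2\sum_iy_{h,i}^2+\frac34N_h^2+n_hL_h(y^2/2)-\frac{n_h^2}4 .
\]
Including the Jacobians and the multinomial coefficient gives \eqref{reduction}. For $r=0$ the computation is the same, starting from $V\circ\zeta=c_V+2\int K\,d\sigma$ and using $\cS=-\sigma(\log\zeta')$.

The semicircle density $\rho_{\rm sc}$ has $\sigma(\log(2\pi\rho_{\rm sc}))=\frac12$, and $\rho\circ\zeta_h=\eps_h\rho_{\rm sc}/\zeta_h'$. Hence
\begin{equation}\label{entropy}
\cS=\sum_h\eps_h\big(\tfrac12+\log\eps_h-\sigma(\log\zeta_h')\big).
\end{equation}
We also have $|t\log t-\eps_h\log\eps_h|\le C|t-\eps_h|$ on $[0,1]$. By \eqref{ZC}, \eqref{Mehta} and \eqref{entropy}, the coefficient of the average in \eqref{reduction} can therefore be written as $e^{\kappa c_VNm}\cZ_N\,a_N(n)$, with $|a_N(n)|\le CN^Ce^{C|n|}$.

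Apply Lemma \ref{HS} to the form $\kappa Q+s|n|^2$, which is admissible by Lemma \ref{coercive}. Write $\xi=(\xi_0,\xi_1,\ldots,\xi_r)$, with $\xi_0$ dual to $n$ and $\xi_h$ dual to $L_h$. For each truncation of $Q$, the quantity to be bounded is
\begin{equation}\label{linearised}
\int\sum_na_N(n)e^{-s|n|^2+\xi_0\cdot n}\prod_h\Phi_{N_h}(w_h+\xi_h)\,d\varpi(\xi),
\end{equation}
where $\Phi_0=1$. By Proposition \ref{key} with small $\eta$, and completing the square in $n$, the summand has modulus at most
\begin{equation}\label{dominate}
CN^C\exp\Big(-c|n|^2+\frac{|\re\xi|^2}{4s}+\frac{\eta_0}2\|\xi\|^2\Big).
\end{equation}
So \eqref{linearised} is $O(N^C)$, uniformly in the truncation. Since $|X_j|\le CN$, the truncation can be removed by dominated convergence. For $r=0$ the same argument applies, with no sum over $n$ and no power of $N$.
\end{proof}

It remains to treat the points that lie away from the support. One such point costs a factor $e^{-cN}$, which need not outweigh the cancellation. We therefore apply Proposition \ref{inner} to the other points as well.

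\begin{proposition}\label{polybound}
For regular $V$ and large $N$ we have $|Z_N|\le CN^C|\cZ_N|$, uniformly for $\kappa\in\cK$ and $\varphi\in\cB$. For $r\ge1$ there is a cutoff $\chi$ such that $Z_N=Z_{N,0}^\chi+O(e^{-cN}|\cZ_N|)$.
\end{proposition}

\begin{proof}
Only $r\ge1$ needs proof. Choose $a_0>a_1>a_2>\cdots$ with limit $a_\infty>2$. Take cutoffs $\chi_\ell$ supported in $(-a_\ell,a_\ell)$ and equal to $1$ near $[-a_{\ell+1},a_{\ell+1}]$. There is $\gamma>0$, independent of $\ell$, such that $\Veff\ge\gamma$ on the support of $1-\hat\chi_\ell$. For a large fixed $M$, insert at each point $x_i$ the partition of unity
\[
1=(1-\hat\chi_0)+(\hat\chi_0-\hat\chi_1)+\cdots+(\hat\chi_{M-2}-\hat\chi_{M-1})+\hat\chi_{M-1}.
\]
Its terms are non-negative, and we label them $0,1,\ldots,M$. Expanding the product assigns a label to each point. Let $\ell$ be the first label less than $M$ that is not used, with $\ell=M$ if there is none. Call the points with label less than $\ell$ \emph{outliers}. Their number $m$ is at least $\ell$.

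The terms with $m\ge M$ are bounded in absolute value. By \eqref{Onsager}, \eqref{ZC} and $|\varphi|\le C(1+\Veff)$, they sum to at most $e^{CN-s\gamma MN/2}|\cZ_N|$, with $C$ independent of $M$. We fix $M$ so that this is $O(e^{-N}|\cZ_N|)$.

If $m<M$ then $\ell<M$. Summing over the labels greater than $\ell$ gives each of the other points the weight $\hat\chi_\ell$. The term with $\ell=m=0$ is $Z^{\chi_0}_{N,0}$. If $\ell\ge1$, the outliers $x_o$ lie in the support of $1-\hat\chi_{\ell-1}$, which is at a positive distance from $\bigcup_h\zeta_h([-a_\ell,a_\ell])$. The integral over the other points is $Z^{\chi_\ell}_{N,m}\big(\varphi+2\kappa\sum_oG(x_o,\cdot)\big)$, and \eqref{innerbound} applies to it with $a=a_\ell$. By \eqref{calZ}, the change of source multiplies $\cZ_N$ by $\prod_oe^{2\kappa NU(x_o)}$. Each outlier thus carries the factor
\[
\big|e^{\kappa N(c_V+2U(x_o)-V(x_o))+\varphi(x_o)}\big|=e^{-sN\Veff(x_o)+\re\varphi(x_o)}\le Ce^{-s\gamma N/2}.
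\]
The interaction among the outliers is bounded, and there are $O(N^M)$ ways to choose them and their labels. These terms therefore sum to $O(e^{-cN}|\cZ_N|)$. Finally, \eqref{innerbound} bounds $Z^{\chi_0}_{N,0}$.
\end{proof}

\section{Large $N$ Solution of the Loop Equations and Continuation in $\beta$}\label{Loop}

We now take $\kappa\in[1,2]$ and expand the reference transforms, uniformly for slowly growing $f$. Let $(f,f)$ denote the bilinear form $\sum f_j^2$ in the circular case and $(f,f)_2$ in the Gaussian case. Let $\fm=0$ in the circular case. In the Gaussian case, let $\fm$ be the linear functional that takes the value $\frac12$ on $T_m(y/2)$ for even $m\ge2$, and the value $0$ for all other $m$.

\begin{proposition}\label{reference}
There are continuous polynomials $\cG_k(f)$ of degree at most $k+2$, with coefficients polynomial in $1/\kappa$, such that for $\kappa\in[1,2]$, $\|f\|\le\log N$ and every $K$,
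\[
\Phi_N(f)=\exp\Big(\sum_{k=0}^KN^{-k}\cG_k(f)\Big)+O\big(N^{C_0-K-1}e^{C_1\|f\|^2}\big).
\]
The constants $C_0,C_1$ do not depend on $K$, and $\cG_0(f)=(f,f)/4\kappa+(\kappa^{-1}-1)\fm(f)$.
\end{proposition}

\begin{proof}
In the Gaussian case put
\[
D_\psi(y,y')=\frac{\psi(y)-\psi(y')}{y-y'},\qquad \Xi\psi=y\psi-2\int D_\psi(\cdot,y')\,d\sigma(y').
\]
In the circular case replace $1/(y-y')$ by $\frac12\cot\frac12(y-y')$ and omit the term $y\psi$. Then $\Xi U_{m-1}(y/2)=2T_m(y/2)$ in the first case, with $U_{m-1}$ the Chebyshev polynomial of the second kind, and $\Xi e^{imy}=-i\,{\rm sgn}(m)e^{imy}$ in the second. So for analytic $u$ the equation $\Xi\psi=u+{\rm const}$ can be solved, boundedly, with an arbitrarily small loss of width. In the Gaussian case the solution is $\psi(y)=\frac1\pi\int_0^\pi D_u(y,2\cos\theta)\,d\theta$. Evaluation on the basis shows that $\sigma(\psi f')=\frac12(u,f)$ and $\sigma(\psi')=\fm(u)$.

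Let $\Psi$ be $e^{tL(f)}$ times a polynomial in $L$ with analytic kernels, where $0\le t\le1$. Let $\partial\Psi(y)$ be the derivative in $y$ of its functional derivative. Integration by parts along the vector field $\sum_i\psi(y_i)\partial_i$ gives the loop equation
\begin{multline}\label{loopeq}
\langle L(u)\Psi\rangle=\Big\langle\frac\Psi N\iint D_\psi\,dL\,dL
+\Big(\sigma+\frac LN\Big)\big((\kappa^{-1}-1)\psi'\Psi+\kappa^{-1}\psi\,\partial\Psi\big)\Big\rangle\\
+O\big(e^{-cN+C_1\|f\|^2}\big).
\end{multline}
The error comes from $\chi'$, which vanishes near $[-2,2]$. By the Gaussian tails in \eqref{nuk}, the spectrum of $J$ leaves a fixed neighbourhood of $[-2,2]$ with probability $O(e^{-cN})$. The stated bound then follows from the Cauchy--Schwarz inequality and Proposition \ref{key} for a larger cutoff. For the same reason $\Phi_N(0)=1+O(e^{-cN})$.

Next, use Proposition \ref{key} with $\delta/4$ in place of $\delta$, and Cauchy's inequality. This gives
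\[
|\langle X_{j_1}\cdots X_{j_d}e^{tL(f)}\rangle|\le C_d\,e^{\frac\delta4\sum m_{j_i}}N^{C_0}e^{C_1\|f\|^2}.
\]
Consequently $\langle\Psi\rangle=O(N^{C_0}e^{C_1\|f\|^2})$ whenever the kernels of $\Psi$ are holomorphic and bounded in width $\delta/2$.

Start from $\frac d{dt}\Phi_N(tf)=\langle L(f)e^{tL(f)}\rangle$ and apply \eqref{loopeq} repeatedly, each time in the first variable of a kernel. Every resulting term either has lower degree in $L$, or gains a factor $1/N$. The joint degree in $(L,f)$ does not rise in the first case, and rises by at most one in the second. After finitely many steps, which can be arranged to lose less than $\delta/2$ in width, every term has degree zero in $L$ or carries $N^{-K-1}$. Increasing $C_1$ by $1$ to absorb powers of $\|f\|$, we obtain
\[
\frac d{dt}\Phi_N(tf)=\Phi_N(tf)\sum_{k=0}^KN^{-k}b_k(f,t)+O\big(N^{C_0-K-1}e^{C_1\|f\|^2}\big).
\]
Here $b_k$ is a polynomial of degree at most $k+2$ in $f$, and $b_0=t(f,f)/2\kappa+(\kappa^{-1}-1)\fm(f)$. For large $N$ the sum over $k\ge1$ is at most $1$ in modulus. Solving this linear equation proves the claim, with $\cG_k=\int_0^1b_k\,dt$ and a larger $C_1$.
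\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The expansion for $\kappa\in[1,2]$.} We write the proof for $r\ge1$. For $r=0$ one omits $n$ and puts $a_N=1$. Let $\xi$ be the Gaussian vector of Lemma \ref{HS} for the real form $Q+|n|^2$ and $s=1$. Put $f_h=w_h+\sqrt\kappa\,\xi_h$. By Propositions \ref{inner} and \ref{polybound},
\begin{equation}\label{realform}
\frac{Z_N}{\cZ_N}=\E\sum_na_N(n)e^{-\kappa|n|^2+\sqrt\kappa\,\xi_0\cdot n}\prod_h\Phi_{N_h}(f_h)+O(e^{-cN}).
\end{equation}
By \eqref{dominate} and \eqref{HSeq}, the region $|n|^2+\|\xi\|^2>M\log N$ contributes $O(N^{C-cM})$. In the complementary region we insert Proposition \ref{reference}, at a cost $O(N^{C+CM-K})$. There \eqref{ZC}, \eqref{Mehta}, \eqref{entropy} and $\sum n_h=0$ also give, to all orders,
\begin{equation}\label{aN}
\log a_N(n)\sim c(\kappa)+\sum_hn_h\big((\kappa-1)\log\eps_h+\sigma(w_h)\big)+\sum_{k\ge1}N^{-k}\pi_k(n;\kappa).
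\end{equation}
The $\pi_k$ are polynomials in $n$, and $c$ and the $\pi_k$ are holomorphic in $\Hp$. Expand in powers of $1/N$, using $N_h=N\eps_h+n_h$, and then remove the restriction on $(n,\xi)$ from the coefficients. This last step again costs $O(N^{C-cM})$, because $\re\cG_0(f)\le|\re f|^2/4\kappa+C\|f\|$. Taking first $M$ and then $K$ large, we get an expansion to all orders.

The coefficient of $N^{-k}$ is a sum over $n\in\mathcal L_N$ of absolutely convergent Gaussian integrals in $\xi$. Each integrand is a polynomial in $(n,f)$ times a common exponential. The part of the exponent that is quadratic in $\xi$ is $\frac14\sum(\xi_h,\xi_h)$, which does not depend on $\kappa$, $n$ or $\varphi$. The part linear in $\xi$ is affine in $(n,\varphi)$ and is a Laurent polynomial in $\sqrt\kappa$. On completing the square, the term with $k=0$ becomes the exponential of a quadratic polynomial in $(n,\varphi)$, and the later terms are polynomial multiples of it. All the coefficients are holomorphic in $\Hp$.

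\emph{The leading term.} Undoing the linearisation, the $k=0$ term is the exponential of the first two terms of \eqref{aN}, multiplied by
\[
\E\exp\Big(\kappa Q(n,L)+\sum_hL_h(w_h)\Big).
\]
Now the $L_h$ are independent Gaussian fields on $[-2,2]$ with Laplace transform $e^{\cG_0}$. In the basis $e_j$ with $a=2$, their coordinates are independent, with means $(\kappa^{-1}-1)\fm(e_j)$ and variance $1/2\kappa$.

Let $L^*$, with coordinates $X^*$, maximise $Q(n,L)-|X|^2$ for the given $n$. The equation $2X^*=\nabla_XQ(n,L^*)$ shows that $X^*$ decays exponentially. By \eqref{Qenergy}, $\sum\zeta_{h*}(L_h^*+n_h\sigma)=\omega_n$, and the maximum is $-T(n)$. Translate $L$ by $L^*$. Since $\log\rho_{\rm sc}={\rm const}-2\sum\fm(e_j)e_j$, the expectation equals its value at $n=0$ times
\[
\exp\Big(-\kappa T(n)+\sum_hL_h^*\big((\kappa-1)\log\rho_{\rm sc}+w_h\big)\Big).
\]
Add the linear term of \eqref{aN}, and use $\rho\circ\zeta_h=\eps_h\rho_{\rm sc}/\zeta_h'$ and $\sum n_h=0$. The exponent becomes $-\kappa T(n)+\omega_n((\kappa-1)\log\rho+\varphi)$. This proves \eqref{expansion} on $[1,2]$.

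\emph{Continuation to $\Hp$.} Take a disc $D$ that contains $\cK\cup[1,2]$ and has closure in $\Hp$. Let $R_K(\kappa)$ be the remainder in \eqref{expansion}. For large $N$ it is holomorphic near $\bar D$. By Proposition \ref{polybound} it is $O(N^C)$ on $\bar D$, with $C$ independent of $K$, and we have shown that it is $O(N^{-K-1})$ on $[1,2]$. The harmonic measure of $[1,2]$ in $D\setminus[1,2]$ has a lower bound $c>0$ on $\cK$. The two-constants theorem \cite[\S4.3]{Ran} gives
\[
R_K=O\big(N^{C-c(K+1+C)}\big)\quad\text{on }\cK .
\]
Apply this with a much larger $K$. The extra terms of the series have bounded coefficients, so they can be absorbed into the error. All the bounds are uniform in $\varphi\in\cB$.
\end{proof}

\begin{remark}\label{line}
Consider the Hermitian ensemble with weight $\prod_{i<j}|\lambda_i-\lambda_j|^{2\kappa}e^{-\kappa N\sum\mathsf V(\lambda_i)}$ on $\R^N$. Suppose that $\mathsf V$ is regular in the analogous sense, and that $\mathsf V(\lambda)\ge(1+c)\log(1+\lambda^2)-C$. Under $\lambda=\tan(x/2)$ its partition function becomes $2^{-\kappa N(N-1)-N}Z_N(\kappa,\varphi)$, with
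\[
V=\mathsf V-\log(1+\lambda^2),\qquad \varphi=(1-\kappa)\log(1+\lambda^2).
\]
This $V$ is regular, and $\varphi$ stays in a fixed class $\cB$ for $\kappa\in\cK$. So Theorem \ref{main} covers the real line as well. The effect of $\varphi$ on the leading sum is to replace $\rho$ by the equilibrium density in $\lambda$.
\end{remark}

\section{Special Cases: Resolvents, Fisher Zeros and the Energy}\label{Special}

\subsection{Connected support}
This case includes the Dyson ensemble with any analytic weight $e^\varphi$, and the Gross--Witten potential $V=-t\cos x$ for real $t\ne\pm1$.

\begin{corollary}\label{onecut}
Let $r\le1$. For large $N$ we have $Z_N(\kappa,\varphi)\ne0$ for all $\kappa\in\cK$ and $\varphi\in\cB$. For all $l\ge1$ and $K$,
\[
W_l=\sum_{k=l-2}^KN^{-k}W_l^{(-k)}+O(N^{-K-1}),
\]
uniformly for $\kappa\in\cK$ and for $z_j$ bounded away from the unit circle. The coefficients are holomorphic in $\Hp$.
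\end{corollary}

\begin{proof}
The right side of \eqref{expansion} is $e^F+O(1/N)$. So $Z_N\ne0$, and $\log(Z_N/\cZ_N)$ has an expansion in $1/N$. By Cauchy's formula it may be differentiated in the $t_j$ of \eqref{Wl}. It remains to show that the coefficient of $N^{-k}$ has degree at most $k+2$ in $\varphi$.

For $k=0$ this was seen in the proof of Theorem \ref{main}. By \eqref{realform}, the higher coefficients that involve $\varphi$ are those of the logarithm of a normalised Gaussian average of $\exp\sum_{k\ge1}N^{-k}\cG_k(f)$. In that average the mean of $f$ is affine in $\varphi$, and its covariance does not depend on $\varphi$. By Wick's theorem the logarithm is a sum over connected graphs. A graph with vertices $\cG_{k_1},\ldots,\cG_{k_d}$ has at least $d-1$ edges. Its degree in $\varphi$ is therefore at most $\sum(k_i+2)-2(d-1)=\sum k_i+2$.
\end{proof}

The exact resolvents satisfy the loop equations, so these coefficients solve them order by order. This justifies the solution scheme of \cite[\S4]{WF} for all $\re\beta>0$.

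\subsection{Disconnected support}
Take $\varphi=0$ and $r\ge2$. The sums
\[
\Theta_N(\kappa)=\sum_{n\in\mathcal L_N}e^{-\kappa T(n)+(\kappa-1)\omega_n(\log\rho)}
\]
depend on $N$ only through the fractional parts of the $N\eps_h$. They thus belong to a compact family of holomorphic functions, each positive on the real axis. By Theorem \ref{main} and Hurwitz's theorem, the number of Fisher zeros in $\cK$ stays bounded, and they are within $o(1)$ of the zeros of $\Theta_N$. For two arcs we can say more. Put
\[
T_0=T(1,-1),\qquad v=\int\log\rho\,d\omega_{(1,-1)} .
\]

\begin{proposition}\label{twocut}
Let $r=2$ and let $N$ be large. If $v=0$ then $Z_N(\cdot,0)$ has no zeros in $\cK$. If $v\ne0$, every zero in $\cK$ is simple and lies within $O(1/N)$ of one of the points
\begin{equation}\label{zeros}
\kappa_{l,m}=\frac{v+(2l+1)\pi i}{v+T_0(2N\eps_1+2m-1)},\qquad l,m\in\Z .
\end{equation}
Conversely, each of these points in $\cK$ lies within $O(1/N)$ of exactly one zero. If in addition $\eps_1$ is irrational, the limit points in $\Hp$ of the zeros, as $N\to\infty$, fill exactly the rays from $0$ through $|v|+(2l+1)\pi i$, $l\in\Z$.
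\end{proposition}

\begin{proof}
Put $n_1=j-N\eps_1$, $q=e^{-\kappa T_0}$ and $z=\exp(2\kappa T_0N\eps_1+(\kappa-1)v)$. By Jacobi's triple product, $\Theta_N$ is a non-vanishing function times
\[
\sum_{j\in\Z}q^{j^2}z^j=\prod_{m\ge1}(1-q^{2m})(1+q^{2m-1}z)(1+q^{2m-1}z^{-1}).
\]
Since $|q|<1$, no two factors vanish together. The zeros in $\Hp$ are simple and are given by \eqref{zeros}. For $v=0$ there are none. The same holds with any real number in place of $N\eps_1$. By compactness, the derivative of $\Theta_N$ at its zeros is bounded below on compact sets, and so is $|\Theta_N|$ away from its zeros. Theorem \ref{main} with $K=0$ and Rouch\'e's theorem give the first assertions. For irrational $\eps_1$, the denominators in \eqref{zeros} accumulate at every real number, which gives the last.
\end{proof}

\begin{remark}
Every value of $v$ occurs. Any density as in (ii) on two arcs belongs to a regular potential: set $V=2U$ on $S$, continue it analytically a short way past the endpoints, and extend it so that $V>2U$ off $S$. Multiplying $\rho$ by constants $c_1,c_2$ on the two arcs changes $v$ by $\log(c_1/c_2)$. The rays nearest the real axis make an angle $\arctan(\pi/|v|)$ with it. Hence no complex neighbourhood of a real temperature is free of zeros for all regular potentials at once.
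\end{remark}

\subsection{The energy at real $\beta$}
The characteristic function of $H_N$ is a ratio of partition functions at complex temperature. Theorem \ref{main} controls it on every bounded interval.

\begin{corollary}\label{LLT}
Let $V$ be regular and $\kappa>0$, and let $\mathbb P$ be the probability measure proportional to $e^{-\kappa H_N}dx$. Put $m_N=N^2I-N\log N-N\cS-Np'(\kappa)$. For every bounded interval $\Delta$ and every real $y$,
\[
\lim_{N\to\infty}\sqrt{2\pi Np''(\kappa)}\;\mathbb P\big(H_N-m_N-y\sqrt N\in\Delta\big)=|\Delta|\,e^{-y^2/2p''(\kappa)} .
\]
\end{corollary}

\begin{proof}
From $p''(\kappa)=\int_0^\infty e^{-\kappa u}\big(1-\frac u{e^u-1}\big)du$ we get
\begin{equation}\label{Levy}
\re p(\kappa+it)-p(\kappa)=-\int_0^\infty e^{-\kappa u}\,\frac{1-\cos tu}{u^2}\Big(1-\frac u{e^u-1}\Big)du .
\end{equation}
This is at most $-ct^2$ for bounded $t$. By Theorem \ref{main}, $Z_N/\cZ_N$ is locally bounded in $\Hp$, hence equicontinuous, and it is bounded below at the real point $\kappa$. Also $\re\varkappa$ does not increase when $\kappa$ is replaced by $\kappa+it$. So the function
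\[
\phi_N(t)=\E e^{-it(H_N-m_N)}=e^{itm_N}\frac{Z_N(\kappa+it,0)}{Z_N(\kappa,0)}
\]
satisfies $|\phi_N(t)|\le Ce^{-cNt^2}$ for bounded $t$, and $\phi_N(t/\sqrt N)\to e^{-p''(\kappa)t^2/2}$. Fourier inversion and dominated convergence give the claim with the indicator of $\Delta$ replaced by any continuous integrable function whose Fourier transform has compact support. The indicator lies between two such functions whose integrals are arbitrarily close.
\end{proof}

\section{A brief literature survey on large $N$ expansions and complex $\beta$}\label{Survey}

The formal solution of the loop equations for general $\beta$ was given by Chekhov and Eynard \cite{CE}, and the circular hierarchy by Witte and Forrester \cite{WF}. For real $\beta$, the rigorous use of these equations goes back to Johansson \cite{Joh}. The theta function of the multi-cut regime was predicted by Bonnet, David and Eynard \cite{BDE}. It was established at leading order by Shcherbina \cite{Sh1}. Borot and Guionnet proved the expansion to all orders, for one cut in \cite{BG1} and for several in \cite{BG2}. For real $\kappa$ and $r\ge1$, Theorem \ref{main} is essentially their result, and the iteration in Proposition \ref{reference} is of the same type as theirs. Our contribution is the extension to $\Hp$, which rests on Propositions \ref{key} and \ref{polybound}.

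The idea of reducing a general potential to the Gaussian one by a change of variables, followed by a Gaussian linearisation of the remaining quadratic form, is due to Shcherbina \cite{Sh1,Sh2}. The smoothing in Lemma \ref{crude} is a standard device for log-gases. The martingale structure behind \eqref{Lsum} is familiar at real $\beta$ from \cite{KS,CMN}. A central limit theorem for the logarithm of the eigenvalue density, and so for the energy, was proved by Bufetov, Mkrtchyan, Shcherbina and Soshnikov \cite{BMSS}. The passage from characteristic functions to Corollary \ref{LLT} follows Stone \cite{Sto}.

Complex weights of another kind, with real $\beta$ and a complex potential, were treated by Guionnet, Kozlowski and Little \cite{GKL}. Complex $\beta$ has recently appeared in the study of the translation invariant bulk limit. Assiotis \cite{Ass} used continuation in $\beta$ to identify the leading oscillatory amplitude of the pair correlation. Li, Qu, Valk\'o and Vir\'ag \cite{LQVV} proved that the pair correlation is holomorphic for $\re\beta>0$, and they too use the two-constants theorem to move estimates off the real axis. Those works concern the limit process, and do not involve a potential or the partition function at finite $N$.

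Zeros in the complex temperature plane were introduced by Fisher \cite{Fis} as a means of locating phase transitions. Corollary \ref{onecut} and Proposition \ref{twocut} show that, for a regular log-gas, they remain in compact subsets of $\Hp$ only when eigenvalues can move between components of the support. Our arguments do not cover critical potentials, hard edges, or statistics on the scale of the eigenvalue spacing.

\end{document}
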